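\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\VH}{\mathbf H}
\newcommand{\VE}{\mathbf E}
\newcommand{\VB}{\mathbf B}
\newcommand{\VX}{\mathbf X}
\newcommand{\VZ}{\mathbf Z}
\newcommand{\Vb}{\mathbf b}
\newcommand{\Ve}{\mathbf e}
\newcommand{\Vf}{\mathbf f}
\newcommand{\Vh}{\mathbf h}
\newcommand{\Vj}{\mathbf j}
\newcommand{\Vm}{\mathbf m}
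\newcommand{\Vp}{\mathbf p}
\newcommand{\Vt}{\mathbf t}
\newcommand{\Vu}{\mathbf u}
\newcommand{\Vv}{\mathbf v}
\newcommand{\Vw}{\mathbf w}
\newcommand{\Vpsi}{\boldsymbol\psi}

\begin{document}

\title{The homogenization limits of H(curl)-problems\\ with arbitrary contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
As long as the contrast of the coefficients stays bounded, the homogenization of an $\VH(\curl)$-problem leads to a problem of the same type. Photonic crystals and metamaterials are often modeled with diverging contrast, where the limit has been identified for particular geometries. We determine the set of all limits. Every nonnegative self-adjoint operator on $L^2(\Omega;\R^3)$ is the homogenized operator of a sequence of $\VH(\curl)$-problems with scalar two-valued coefficients. For nonmagnetic media, the inverse Maxwell operators are norm dense in the nonnegative compact operators on divergence-free fields. In the periodic case we characterize the band structures of three-dimensional photonic crystals made of two isotropic nonmagnetic materials: ordered continuous functions on the Brillouin zone are uniform limits of the lowest band functions if and only if they are even and the first two vanish at the origin. In particular, any number of complete band gaps can be placed at prescribed positions. All results follow from one explicit construction with wound wires.
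\end{abstract}

\section{Introduction}

A fine mixture of ordinary materials can respond to electromagnetic fields in a way that none of its constituents does. Band gaps, artificial magnetism and negative refraction are well-known examples \cite{JJWM}. The underlying model is a curl-curl-problem with rough coefficients, and homogenization asks which macroscopic problem it represents.

For bounded contrast the answer is known. The limit is again a local curl-curl-problem, possibly with anisotropic coefficients \cite{JKO,WK}. Gallistl, Henning and Verf\"urth \cite{GHV} gave a quantitative counterpart that needs neither periodicity nor scale separation: the solution is described by a coarse function and an exponentially localized corrector. Further developments can be found in \cite{HP,MZ}. In these results the contrast enters the constants or the dimension of the local spaces. However, many of the effects that motivate the theory are obtained in a regime where the contrast diverges. This leaves the question of what a homogenized $\VH(\curl)$-problem can be if neither the geometry nor the contrast is restricted.

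This paper answers that question, using only scalar coefficients with two values. There are three results.
\begin{enumerate}
\item Every closed nonnegative quadratic form on $L^2(\Omega;\R^3)$ occurs as a homogenized energy, with strong convergence of the solutions (Theorem~\ref{thm:closure}). Consequently, the stiffness matrix and the basis functions of an ideal numerical homogenization method can be prescribed at will.
\item For nonmagnetic media, the inverse Maxwell operator can be prescribed up to an arbitrarily small error in operator norm. The weak limits of the frequency response are exactly the normalized operator-valued Stieltjes functions (Theorem~\ref{thm:nonmagnetic}).
\item Any finite number of band functions of a nonmagnetic photonic crystal can be prescribed, up to an arbitrarily small error on the whole Brillouin zone. The only constraints are time-reversal symmetry and the two branches that start at frequency zero (Theorem~\ref{thm:bands}).
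\end{enumerate}

The closest earlier results concern other equations. Limits of diffusion energies are Dirichlet forms \cite{Mosco}, so they obey a maximum principle. Camar-Eddine and Seppecher proved that in three dimensions all Dirichlet forms vanishing on constants occur \cite{CS02}, and that the closure of the elasticity functionals consists of all nonnegative lower semicontinuous objective quadratic functionals \cite{CS03}. We are not aware of such a characterization for Maxwell's equations. There, rigorous high-contrast limits are available for specific periodic structures, such as split rings \cite{BS}, dielectric resonators \cite{BBF,CC} and combinations of rings and wires \cite{LS}. Milton \cite{Milton} gave a formal construction of arbitrary local material tensors at one frequency, and Milton and Seppecher \cite{MS} studied the response of discrete electromagnetic circuits.

The existence of band gaps was proved by Figotin and Kuchment \cite{FK} in two dimensions and by Filonov \cite{Filonov} in three dimensions; see also the survey \cite{Kuchment}. For scalar operators one can prescribe finitely many eigenvalues \cite{CdV} and, approximately, finitely many gaps \cite{Khr}. Dispersion curves of mass-spring chains have been designed by means of long-range springs \cite{Kazemi}. Theorem~\ref{thm:bands} prescribes the entire dispersion relation for the three-dimensional Maxwell system.

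The main tool is a wire that runs through many coils in series. Its energy is the square of an arbitrary linear functional of the magnetic field. Forming linear combinations by means of windings is a classical device of network synthesis \cite{Belevitch}, and conducting loops are the standard source of artificial magnetism \cite{Pendry}. The plan of first realizing elementary nonlocal terms and then arguing by density is that of \cite{CS02,CS03}. What we add is an error estimate in operator norm for the continuum problem, which in particular excludes spurious resonances.

Section~\ref{sec:model} fixes the setting and Section~\ref{sec:motivation} explains the mechanism. The synthesis result is stated in Section~\ref{sec:synthesis}. We apply it to bounded domains in Section~\ref{sec:closure} and to crystals in Section~\ref{sec:bands}. Its proof is given in Section~\ref{sec:proof}.

We write $a\lesssim b$ for $a\le Cb$, where $C$ is independent of the parameters that are sent to a limit in the argument at hand.

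\section{Model problem}\label{sec:model}

Let $\Omega\subset\R^3$ be a bounded, contractible Lipschitz domain. The spaces $\VH(\curl)$, $\VH_0(\curl)$ and $\VH(\Div)$ on $\Omega$ are defined as in \cite{Monk}. We denote the $L^2$ inner product and norm by $(\cdot,\cdot)$ and $\|\cdot\|$, with a subscript if the domain needs to be specified, and we put $(\Vm\otimes\Vm)\Vv:=(\Vv,\Vm)\Vm$. Spaces on $\Omega$ are real. They are complexified when a complex parameter occurs.

A \emph{coefficient} is a measurable scalar function bounded above and below by positive constants. It is called \emph{two-phase} if it takes at most two values. Given coefficients $\mu,\eps$, a number $z\in\C_*:=\C\setminus(-\infty,0]$ and $\Vf\in L^2(\Omega)^3$, we seek $\Vu\in\VH_0(\curl)$ with
\begin{equation}\label{eq:problem}
(\mu\curl\Vu,\curl\Vv)+z(\eps\Vu,\Vv)=(\Vf,\Vv)\qquad\text{for all }\Vv\in\VH_0(\curl).
\end{equation}
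This is the problem of \cite{GHV} with $\kappa=z\eps$. As there, $\mu$ is the inverse permeability. Positive $z$ arise from time steps for eddy currents, and $z=-\omega^2$ with nonreal $\omega$ describes damped time-harmonic fields. We write $\Vu=S_{\mu,\eps}(z)\Vf$. Since $S_{\mu,\eps}(z)=\eps^{-1/2}(A+z)^{-1}\eps^{-1/2}$ with a nonnegative self-adjoint operator $A$, we have
\begin{equation}\label{eq:resolvent}
\|S_{\mu,\eps}(z)\|_{L^2\to L^2}\le 1/\dist(z,(-\infty,0])\qquad\text{if }\eps\ge1.
\end{equation}

We use three standard facts on vector potentials, see \cite{ABDG,Monk}.
\begin{itemize}
\item[(F1)] If $G$ is a bounded contractible Lipschitz domain, every $\Vv\in\VH(\curl,G)$ can be written as $\Vv=\Vw+\nabla\psi$ with $\psi\in H^1(G)$ and $\|\Vw\|_{H^1(G)}\le C_G\|\curl\Vv\|_G$.
\item[(F2)] The space $\VX:=\curl\VH(\curl)$ consists of all divergence-free $L^2$ fields. Its orthogonal complement is $\nabla H^1_0(\Omega)$.
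\item[(F3)] The space $\VZ:=\curl\VH_0(\curl)$ is closed in $L^2$, and the kernel of $\curl$ in $\VH_0(\curl)$ is $\nabla H^1_0(\Omega)$. The map that sends $\VB\in\VZ$ to its divergence-free potential in $\VH_0(\curl)$ is compact as a map into $L^2$.
\end{itemize}

\paragraph{Nonmagnetic media.}
For $\mu=1$ we define a compact positive operator $T_\eps$ on $\VZ$ by
\begin{equation}\label{eq:T}
(T_\eps\VB,\VB):=\min\{(\eps\VE,\VE)\mid \VE\in\VH_0(\curl),\ \curl\VE=\VB\}.
\end{equation}
The minimizer is characterized by $\Div(\eps\VE)=0$. It satisfies $(\eps\VE,\Vv)=(T_\eps\VB,\curl\Vv)$ for all $\Vv\in\VH_0(\curl)$. If $\Div\Vf=0$, then $(\Vf,\Vv)=(\Vh,\curl\Vv)$ for a unique $\Vh\in\VZ$, and the solution of \eqref{eq:problem} satisfies
\begin{equation}\label{eq:response}
\curl\Vu=(I+zT_\eps)^{-1}\Vh .
\end{equation}
Thus $T_\eps$ is the inverse of the Maxwell operator $\curl\eps^{-1}\curl$. Its eigenvalues are $\omega_j^{-2}$, where $\omega_j$ are the resonant frequencies of the cavity.

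\paragraph{Periodic media.}
Let $Y:=(0,1)^3$ and $\T:=\R^3/2\pi\Z^3$. We represent $k\in\T$ in $[-\pi,\pi]^3$. The spaces $H^1_k$ and $\VH_k(\curl)$ consist of complex functions that are locally in $H^1$ and $\VH(\curl)$, respectively, and satisfy $v(x+g)=e^{ik\cdot g}v(x)$ for $g\in\Z^3$. Norms and inner products are taken over $Y$.

For $k\ne0$, the space $\VZ_k:=\curl\VH_k(\curl)$ consists of all divergence-free fields with this quasi-periodicity. For a $\Z^3$-periodic coefficient $\eps$ we define $T_\eps(k)$ on $\VZ_k$ as in \eqref{eq:T}, with $\VH_k(\curl)$ in place of $\VH_0(\curl)$. We denote its eigenvalues by $\omega^\eps_j(k)^{-2}$, where $\omega_1^\eps(k)\le\omega_2^\eps(k)\le\dots$. These are the \emph{band functions}. They are continuous on $\T\setminus\{0\}$, and the closure of the union of their ranges is the frequency spectrum of the crystal \cite{Kuchment}.

\section{Motivation of the approach}\label{sec:motivation}

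This section is heuristic and is not used in the proofs. In a diffusion problem, a thin, highly conducting fiber from $x$ to $y$ contributes a multiple of $|u(x)-u(y)|^2$ to the energy. Sums of such terms decrease under truncation of $u$. This property survives in every limit.

The situation is different for \eqref{eq:T}. Suppose that $\eps=\beta$ in a closed wire of cross section $r^2$ and length $\ell$, and that $\eps$ is negligible elsewhere. By adding a gradient we can spread the tangential component of $\VE$ evenly along the wire, and only the circulation remains:
\[
(T_\eps\VB,\VB)\approx\frac{\beta r^2}{\ell}\Bigl|\oint\VE\cdot\Vt\,ds\Bigr|^2 .
\]
The circulation is a flux of $\VB$. Now wind the wire around many small cubes, with a density of turns proportional to $N|\Vm|$ and with axes given by the direction of a field $\Vm$. The circulation is then of the order $N\int\VB\cdot\Vm$, and the length is of the order $N$. The choice $\beta r^2=1/N$ therefore produces a multiple of
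\[
\Bigl|\int\VB\cdot\Vm\,dx\Bigr|^2 .
\]
There is no sign condition on $\Vm$, since each coil can be wound in either direction. Fields that circulate inside the cross section contribute at most $\beta r^2\|\VB\|^2=\|\VB\|^2/N$, so they disappear in the limit. Finally, three dimensions leave room for any number of disjoint wires, and their energies add up.

\section{Synthesis of flux energies}\label{sec:synthesis}

We treat bounded domains and crystals together, in the following two settings.
\begin{itemize}
\item[(B)] We are given $\Vm_1,\dots,\Vm_M\in L^2(\Omega;\R^3)$, and we set $V:=\VH(\curl)$ and $V^0:=H^1_0(\Omega)$.
\item[(P)] We are given compactly supported $\Vm_1,\dots,\Vm_M\in L^2(\R^3;\R^3)$, and we set $V:=\VH_k(\curl)$ and $V^0:=H^1_k$ with arbitrary $k\in\T$.
\end{itemize}
In both cases we put
\[
q(\VB):=\sum_{i=1}^M\Bigl|\int\VB\cdot\Vm_i\,dx\Bigr|^2 ,
\]
where the integral extends over $\Omega$ in (B) and over $\R^3$ in (P).

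\begin{proposition}[Synthesis]\label{prop:synthesis}
For every $\eta>0$ there is a two-phase coefficient $a$ such that all $\VE\in V$ satisfy
\begin{align}
(a\VE,\VE)&\ge q(\curl\VE)-\eta\|\curl\VE\|^2,\label{eq:lower}\\
\inf_{\varphi\in V^0}\bigl(a(\VE-\nabla\varphi),\VE-\nabla\varphi\bigr)&\le q(\curl\VE)+\eta\bigl(\|\VE\|^2+\|\curl\VE\|^2\bigr).\label{eq:upper}
\end{align}
In setting \textup{(P)}, $a$ is $\Z^3$-periodic and independent of $k$.
\end{proposition}

The proof is postponed to Section~\ref{sec:proof}. No boundary condition is imposed on $\VE$ in (B). We can therefore apply the proposition to the magnetic as well as to the electric field.

\section{The homogenized problems}\label{sec:closure}

\subsection{General coefficients}

Let $\mathfrak a$ be a closed nonnegative symmetric form in $L^2(\Omega;\R^3)$, whose domain need not be dense. Let $S_{\mathfrak a}(z)\Vf$ denote the element $\Vu$ of its domain with
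\[
\mathfrak a(\Vu,\Vv)+z(\Vu,\Vv)=(\Vf,\Vv)\qquad\text{for all }\Vv\text{ in the domain of }\mathfrak a .
\]
If $\mathfrak a$ is the form of a nonnegative self-adjoint operator $A$, then $S_{\mathfrak a}(z)=(A+z)^{-1}$. The map $\mathfrak a\mapsto S_{\mathfrak a}(1)$ is a bijection onto the self-adjoint operators $S$ with $0\le S\le I$, and $S_{\mathfrak a}(z)=S(I+(z-1)S)^{-1}$.

\begin{theorem}[Closure of the set of $\VH(\curl)$-problems]\label{thm:closure}
For every such form $\mathfrak a$ there are two-phase coefficients $\mu_n$ and $\eps_n\ge1$ such that
\[
S_{\mu_n,\eps_n}(z)\Vf\to S_{\mathfrak a}(z)\Vf\quad\text{in }L^2(\Omega)^3\qquad\text{for all }\Vf\in L^2(\Omega)^3,\ z\in\C_* .
\]
In particular, an operator on $L^2(\Omega;\R^3)$ is a strong limit of solution operators $S_{\mu,\eps}(1)$ with two-phase coefficients if and only if it is bounded, self-adjoint and nonnegative.
\end{theorem}

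\begin{proof}
The last statement follows from the first and the identity $S_{t\mu,t\eps}=t^{-1}S_{\mu,\eps}$ for $t>0$. Its converse direction is the uniform boundedness principle.

By \eqref{eq:resolvent} and Vitali's theorem, it suffices to obtain convergence for rational $z>0$ and for $\Vf$ in a countable subset of $\VH(\Div)$ that is dense in $L^2$. This notion of convergence is metrizable. We may therefore approximate in several steps and pass to a diagonal sequence at the end.

\emph{Step 1: reduction to finite rank.} Let $S:=S_{\mathfrak a}(1)$. For $0<\theta<1$ we can write $\theta S=Q(I+Q)^{-1}$ with a bounded operator $Q\ge0$. Replacing $S$ by $\theta S$ replaces $S_{\mathfrak a}(z)$ by $Q(I+zQ)^{-1}$, and this converges to $S_{\mathfrak a}(z)$ as $\theta\to1$. Every bounded $Q\ge0$ is a strong limit of operators of the form
\[
Q=\sum_{i=1}^M\Vm_i\otimes\Vm_i,\qquad \Vm_i\in C_c^\infty(\Omega;\R^3).
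\]
It is thus enough to approximate $Q(I+zQ)^{-1}$ for $Q$ of this form.

\emph{Step 2: choice of $\eps$.} For an integer $l\ge2$, let $W$ be the union of the slabs $\{0<x_1-j/l<l^{-2}\}$, $j\in\Z$. Set $\eps:=l^3$ in $W$ and $\eps:=1$ elsewhere. Extend $\varphi\in H^1_0(\Omega)$ by zero. The one-dimensional Poincar\'e inequality in $x_1$ on each period and the Friedrichs inequality in $x_2$ inside $W$ give
\begin{equation}\label{eq:poincare}
\|\varphi\|^2\lesssim l\|\varphi\|_W^2+l^{-2}\|\partial_1\varphi\|^2
\lesssim l\|\partial_2\varphi\|_W^2+l^{-2}\|\partial_1\varphi\|^2
\lesssim l^{-2}(\eps\nabla\varphi,\nabla\varphi).
\end{equation}
Put $\tilde\Vm_i:=\Vm_i1_{\Omega\setminus W}$ and $\tilde Q:=\sum_i\tilde\Vm_i\otimes\tilde\Vm_i$. Then $\tilde Q\to Q$ in norm as $l\to\infty$.

\emph{Step 3: choice of $\mu$.} Let $a$ be given by Proposition~\ref{prop:synthesis} for the fields $\tilde\Vm_i$ and a tolerance $\eta$, and set $\mu:=1/a$. For $\Vu=S_{\mu,\eps}(z)\Vf$, the field $\Vh:=\mu\curl\Vu$ belongs to $\VH(\curl)$ and satisfies $\curl\Vh=\Vf-z\eps\Vu$. Moreover, $(a\Vh,\Vv)=(\Vu,\curl\Vv)$ for all $\Vv\in\VH(\curl)$. Hence $\Vj:=\curl\Vh$ minimizes
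\[
q_a(\Vj)+z^{-1}\bigl(\eps^{-1}(\Vf-\Vj),\Vf-\Vj\bigr)\quad\text{over }\VX,
\qquad\text{where } q_a(\Vj):=\min_{\curl\Vv=\Vj}(a\Vv,\Vv).
\]
By \eqref{eq:lower}, \eqref{eq:upper} and (F1), we have $|q_a(\Vj)-(\tilde Q\Vj,\Vj)|\lesssim\eta\|\Vj\|^2$ on $\VX$. Let $\eta\to0$ with $l$ fixed. The second term of the functional is coercive, so $\Vj$ converges in $L^2$ to the minimizer $\Vj_*\in\VX$ of
\begin{equation}\label{eq:dual}
(\tilde Q\Vj,\Vj)+z^{-1}\bigl(\eps^{-1}(\Vf-\Vj),\Vf-\Vj\bigr).
\end{equation}
Consequently, $\Vu$ converges to $\Vu_*:=(z\eps)^{-1}(\Vf-\Vj_*)$.

\emph{Step 4: the limit $l\to\infty$.} The Euler--Lagrange equation of \eqref{eq:dual} and (F2) show that $\Vu_*=\tilde Q\Vj_*+\nabla\varphi$ for some $\varphi\in H^1_0(\Omega)$. Since $\eps\tilde\Vm_i=\tilde\Vm_i$, it follows that
\begin{equation}\label{eq:EL}
(I+z\tilde Q)\Vj_*=\Vf-z\eps\nabla\varphi .
\end{equation}
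We have $\tilde Q\Vj_*=\sum_ic_i\tilde\Vm_i$, and comparison with $\Vj=0$ in \eqref{eq:dual} gives $\sum_ic_i^2\le z^{-1}\|\Vf\|^2$. Put $\Vm:=\sum_ic_i\Vm_i$. We test \eqref{eq:EL} with $\nabla\varphi$ and use $\Div\Vj_*=0$ and \eqref{eq:poincare} to get
\[
z(\eps\nabla\varphi,\nabla\varphi)=-\bigl(\Div(\Vf-z\Vm),\varphi\bigr)+z(\Vm,\nabla\varphi)_{W}
\lesssim l^{-1}(\eps\nabla\varphi,\nabla\varphi)^{1/2}.
\]
Thus $\|\nabla\varphi\|\lesssim l^{-1}$. The operator $\tilde Q(I+z\tilde Q)^{-1}$ only depends on the values of its argument outside $W$, where $\eps=1$. Therefore \eqref{eq:EL} yields
\[
\Vu_*=\tilde Q(I+z\tilde Q)^{-1}(\Vf-z\nabla\varphi)+\nabla\varphi\longrightarrow Q(I+zQ)^{-1}\Vf .\qedhere
\]
\end{proof}

\begin{remark}
Strong resolvent convergence is equivalent to Mosco convergence of the forms \cite{Mosco}. Hence the energies $\int\mu_n|\curl\Vv|^2+(\eps_n-1+\frac1n)|\Vv|^2$ Mosco-converge to $\mathfrak a$. The Mosco closure of the $\VH(\curl)$-energies is thus the set of all closed nonnegative quadratic forms. This is the analogue of \cite{CS02,CS03}, but here no structural condition remains.
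\end{remark}

We next describe what this means for numerical homogenization. Take $z=1$, and let the coarse degrees of freedom be $(\cdot,\Vf_1),\dots,(\cdot,\Vf_M)$ with linearly independent $\Vf_i\in L^2(\Omega;\R^3)$. They may, for instance, define an $L^2$-bounded commuting projection onto N\'ed\'elec elements \cite{AG}. The ideal corrected basis function with index $i$ minimizes the energy of \eqref{eq:problem} subject to $(\Vv,\Vf_j)=\delta_{ij}$ for all $j$. The ideal stiffness matrix is the Gram matrix of these functions in the energy inner product, see \cite{AHP}.

\begin{conclusion}
Let $\mathsf K\in\R^{M\times M}$ be symmetric and positive definite, and let $\Vpsi_1,\dots,\Vpsi_M\in L^2(\Omega;\R^3)$ satisfy $(\Vpsi_i,\Vf_j)=\delta_{ij}$. There is a sequence of two-phase coefficients whose ideal stiffness matrices converge to $\mathsf K$ and whose ideal basis functions converge to the $\Vpsi_i$ in $L^2$.
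\end{conclusion}

\begin{proof}
For a solution operator $S_n$, the stiffness matrix $\mathsf K_n$ is the inverse of $((S_n\Vf_j,\Vf_i))_{ij}$, and the basis functions are $\sum_j(\mathsf K_n)_{ij}S_n\Vf_j$. Apply Theorem~\ref{thm:closure} to the operator $S\Vf:=\sum_{i,j}(\mathsf K^{-1})_{ij}(\Vf,\Vpsi_j)\Vpsi_i$.
\end{proof}

In particular, for such degrees of freedom there is no decay estimate for the ideal basis functions or the matrix entries that is uniform in the contrast.

\subsection{Nonmagnetic media}

We now fix $\mu=1$. A \emph{normalized operator measure} is a weakly countably additive map $\rho$ from the Borel subsets of $[0,\infty]$ to the nonnegative self-adjoint operators on $\VZ$ such that $\rho([0,\infty])=I$.

\begin{theorem}[Closure of the set of nonmagnetic media]\label{thm:nonmagnetic}\leavevmode
\begin{itemize}
\item[(i)] The closure of $\{T_\eps\mid\eps\text{ two-phase}\}$ in operator norm is the set of all compact nonnegative self-adjoint operators on $\VZ$.
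\item[(ii)] A family $(R(z))_{z\in\C_*}$ is the limit, in the weak operator topology for each $z$, of response operators $(I+zT_{\eps_n})^{-1}$ with two-phase $\eps_n$ if and only if
\[
R(z)=\int_{[0,\infty]}\frac{d\rho(t)}{1+zt}
\]
for a normalized operator measure $\rho$. Here the integrand is zero at $t=\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Norm limits of the $T_\eps$ are compact and nonnegative. Conversely, it suffices to approximate $T=\sum_{i=1}^M\Vm_i\otimes\Vm_i$ with $\Vm_i\in\VZ$. Let $\eps:=a$ be given by Proposition~\ref{prop:synthesis}. Then \eqref{eq:lower} gives $T_\eps\ge T-\eta I$. Applying \eqref{eq:upper} to the divergence-free potential of $\VB$ gives $T_\eps\le T+C\eta I$, with $C$ depending only on $\Omega$.

(ii) We say that $\rho_n\to\rho$ if $\int\phi\,d\rho_n\to\int\phi\,d\rho$ in the weak operator topology for every $\phi\in C([0,\infty])$. By separability and the Riesz representation theorem, this makes the set of normalized operator measures compact and metrizable. The spectral measure of $T_\eps$ belongs to this set, and $t\mapsto(1+zt)^{-1}$ is continuous on $[0,\infty]$. This proves necessity.

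For sufficiency we show that these spectral measures are dense. Measures $\rho=\sum_{l=1}^L\rho_l\delta_{t_l}$ with finite $t_l$ are dense, so we consider one of them and use Naimark's dilation. Let $\VZ'\subset\VZ$ be finite-dimensional. The map $\VB\mapsto(\rho_l^{1/2}\VB)_l$ is an isometry of $\VZ'$ into $\VZ^L$. It extends to a unitary map $U:\VZ\to\VZ^L$, because both orthogonal complements are separable and infinite-dimensional. The bounded operator $T:=U^*\operatorname{diag}(t_l)U\ge0$ satisfies
\[
(\phi(T)\VB,\VB')=\sum_l\phi(t_l)(\rho_l\VB,\VB')\qquad\text{for all }\VB,\VB'\in\VZ' .
\]
Hence $\rho$ is a limit of spectral measures of bounded nonnegative operators. Each such $T$ is the strong limit of $P_nTP_n$ with finite-rank orthogonal projections $P_n$, and then $\phi(P_nTP_n)\to\phi(T)$ strongly. Part (i) finishes the proof.
\end{proof}

By \eqref{eq:response}, part (ii) describes all homogenization limits of $\curl\Vu$ for divergence-free sources. Part (i) is a spectral statement. Given orthonormal $\VB_1,\dots,\VB_n\in\VZ$ and $0<\omega_1<\dots<\omega_n$, apply it to $\sum_j\omega_j^{-2}\VB_j\otimes\VB_j$. We obtain a cavity whose first $n$ frequencies and magnetic modes are as close to $\omega_j$ and $\VB_j$ as we wish, and whose next frequency is arbitrarily large.

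\section{Band structures of photonic crystals}\label{sec:bands}

\begin{theorem}[Closure of the set of band structures]\label{thm:bands}
Let $n\ge2$, and let $0\le\omega_1^*\le\dots\le\omega_n^*$ be continuous functions on $\T$. The following are equivalent.
\begin{itemize}
\item[(a)] For every $\tau>0$ there is a $\Z^3$-periodic two-phase coefficient $\eps$ such that $|\omega^\eps_j(k)-\omega_j^*(k)|\le\tau$ for all $k\in\T\setminus\{0\}$ and $j\le n$.
\item[(b)] All $\omega_j^*$ are even, and $\omega_1^*(0)=\omega_2^*(0)=0$.
\end{itemize}
If \textup{(b)} holds, one can also achieve $\omega^\eps_{n+1}\ge1/\tau$ on $\T\setminus\{0\}$.
\end{theorem}

The difficulty lies near $k=0$. There even a tiny background permittivity is not a small perturbation, and it produces two steep branches that could cross all gaps. We avoid this by letting the two lowest prescribed modes turn into plane waves near the origin.

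Let $P_k$ denote the orthogonal projection of $\VZ_k$ onto the two-dimensional space of plane waves $\Ve\,e^{ik\cdot x}$ with $\Ve\cdot k=0$. We call a continuous map $\Vv:\T\to L^2(Y;\C^3)$ \emph{admissible} if $\Vv(-k)=\overline{\Vv(k)}$.

\begin{lemma}\label{lem:bloch}
Let $\Vv_1,\dots,\Vv_M$ be admissible, and let $Q(k)$ be the operator on $\VZ_k$ with quadratic form $\sum_i|(\VB,\Vv_i(k))|^2$. For every $\eta>0$ there is a periodic two-phase coefficient $\eps$ with
\begin{equation}\label{eq:sandwich}
Q(k)-2\eta I\le T_\eps(k)\le Q(k)+3\eta I+\eta|k|^{-2}P_k\qquad\text{for all }k\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
The Fourier coefficients of an admissible map are real-valued fields. By Fej\'er's theorem, $\Vv_i$ is therefore a uniform limit of maps $k\mapsto\sum_ge^{-ik\cdot g}\Vm_i(\cdot+g)|_Y$ with real, compactly supported $\Vm_i\in L^2(\R^3)^3$. The inner product of $\VB\in\VZ_k$ with this sum equals $\int_{\R^3}\VB\cdot\Vm_i$. We can thus choose the $\Vm_i$ such that $|(Q(k)\VB,\VB)-q(\VB)|\le\eta\|\VB\|^2$ for all $k$.

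Let $\eps:=a$ be given by Proposition~\ref{prop:synthesis}. The lower bound follows from \eqref{eq:lower}. For the upper bound, apply \eqref{eq:upper} to the divergence-free potential $\VE\in\VH_k(\curl)$ of $\VB$. All wave vectors in $k+2\pi\Z^3$ other than $k$ have length at least $\pi$. Hence $\|\VE\|^2\le\|\VB\|^2+|k|^{-2}\|P_k\VB\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bands}]
Complex conjugation shows that band functions are even. The min-max principle on the range of $P_k$ gives $\omega_2^\eps(k)\le|k|/\sqrt{\min\eps}$. So (a) implies (b).

Assume (b). It suffices to prove the assertion with $2\tau$ in place of $\tau$ in (a). Put $\lambda_j:=\max\{\omega_j^*,\tau\}^{-2}$ for $j\le n$ and $\lambda_{n+1}:=0$. Let $0<\delta<1$ be so small that $\lambda_1=\lambda_2=\tau^{-2}$ for $|k|\le3\delta$.

\emph{Step 1: the modes.} Fix real orthonormal divergence-free fields $\Vb_1,\dots,\Vb_n\in C_c^\infty(Y)^3$. Extended quasi-periodically, they lie in every $\VZ_k$. They have mean value zero, so $\|P_k\Vb_j\|\lesssim|k|$.

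Next we need a basis of plane waves that is compatible with complex conjugation. Let $\Ve_1,\Ve_2,\Ve_3$ be the unit vectors. For $\hat k=k/|k|$ put
\[
\Vw:=\hat k\times(i\Ve_3+\hat k_3\Ve_1),\qquad
\Vp_1(k):=\frac{\Vw}{|\Vw|}\,e^{ik\cdot x},\qquad
\Vp_2(k):=i\hat k\times\frac{\overline\Vw}{|\Vw|}\,e^{ik\cdot x}.
\]
The imaginary part of $\Vw$ vanishes only for $\hat k=\pm\Ve_3$, and there its real part does not vanish. The fields $\Vp_1(k),\Vp_2(k)$ form an orthonormal basis of the range of $P_k$. They depend continuously on $k$ for $0<|k|<\pi$, and $\Vp_j(-k)=\overline{\Vp_j(k)}$.

Let $\theta$ be a continuous function of $|k|$ with $\theta=0$ for $|k|\le2\delta$ and $\theta=\pi/2$ for $|k|\ge3\delta$. Define
\[
\Vv_j:=\cos\theta\,\Vp_j+\sin\theta\,\Vb_j\quad(j=1,2),\qquad \Vv_j:=\Vb_j\quad(3\le j\le n),
\]
and set $Q(k):=\sum_{j\le n}\lambda_j\,\Vv_j\otimes\Vv_j$. The Gram matrix of the $\Vv_j(k)\in\VZ_k$ differs from the identity by $O(\delta)$, uniformly in $k\ne0$. For small $\delta$, the $j$th largest eigenvalue of $Q(k)$ is therefore $(1+O(\delta))\lambda_j(k)$ for $j\le n+1$.

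\emph{Step 2: admissibility.} The maps $\Vv_1,\Vv_2$ are discontinuous at $k=0$. For $0<|k|\le2\delta$ and $\VB\in\VZ_k$, however, the Fourier coefficient of $\VB$ at $e^{ik\cdot x}$ is orthogonal to $k$. Hence
\[
\sum_{j=1}^2\lambda_j|(\VB,\Vv_j)|^2=\tau^{-2}\|P_k\VB\|^2=\tau^{-2}\sum_{l=1}^3|(\VB,\Ve_le^{ik\cdot x})|^2 .
\]
Let $0\le\zeta\le1$ be a continuous function of $|k|$ with $\zeta=1$ for $|k|\le\delta$ and $\zeta=0$ for $|k|\ge2\delta$. Then $Q(k)$ is the operator generated by the admissible maps
\[
\sqrt{(1-\zeta)\lambda_j}\,\Vv_j\ \ (j=1,2),\qquad \tau^{-1}\sqrt\zeta\,\Ve_le^{ik\cdot x}\ \ (l=1,2,3),\qquad \sqrt{\lambda_j}\,\Vb_j\ \ (3\le j\le n).
\]
Let $\eps$ be given by Lemma~\ref{lem:bloch}, and write $\lambda_j^\eps:=(\omega_j^\eps)^{-2}$.

\emph{Step 3: the eigenvalues.} By \eqref{eq:sandwich} and the min-max principle, we have for $j\le n+1$
\begin{align*}
\lambda_j^\eps(k)&\ge(1-C\delta)\lambda_j(k)-2\eta&&\text{for all }k\ne0,\\
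\lambda_j^\eps(k)&\le(1+C\delta)\lambda_j(k)+(3+\delta^{-2})\eta&&\text{for }|k|\ge\delta .
\end{align*}
For $0<|k|<\delta$, the right-hand side of \eqref{eq:sandwich} is the sum of $\sum_{j=3}^n\lambda_j\Vb_j\otimes\Vb_j+3\eta I$ and a multiple of $P_k$, which has rank two. Therefore
\[
\lambda_j^\eps(k)\le\lambda_j(k)+3\eta\qquad\text{for }0<|k|<\delta\text{ and }3\le j\le n+1 .
\]
The functions $\lambda_1,\dots,\lambda_n$ are bounded above and away from zero. We choose first $\delta$ and then $\eta$ small. This gives $\omega_{n+1}^\eps\ge1/\tau$ and $|\omega_j^\eps-\max\{\omega_j^*,\tau\}|\le\tau$ for $j\le n$, except possibly when $j\le2$ and $|k|<\delta$. In that case the lower bound for $\lambda_j^\eps$ gives $0\le\omega_j^\eps\le2\tau$, while $0\le\omega_j^*\le\tau$. In all cases $|\omega_j^\eps-\omega_j^*|\le2\tau$.
\end{proof}

\begin{conclusion}[Prescribed complete gaps]
Let $0=a_1\le b_1<a_2\le b_2<\dots<a_m\le b_m$. For every sufficiently small $\tau>0$ there is a periodic, isotropic, nonmagnetic two-phase medium whose frequency spectrum below $1/\tau$ consists of exactly $m$ intervals, with endpoints within $\tau$ of $a_j$ and $b_j$.
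\end{conclusion}

\begin{proof}
Choose even functions $\omega_1^*=\omega_2^*$ with range $[0,b_1]$ that vanish at $k=0$. For $2\le j\le m$, choose an even function $\omega_{j+1}^*$ with range $[a_j,b_j]$. Apply Theorem~\ref{thm:bands}.
\end{proof}

Multiplying $\eps$ by a constant only changes the unit of frequency. Up to this unit, all crystals in this section consist of a single lossless dielectric in vacuum.

\section{Proof of the synthesis result}\label{sec:proof}

We first compute the energy of one wire and the flux through one coil. Then we connect the coils and prove Proposition~\ref{prop:synthesis}. For $r>0$, let $b_r$ be $r^{-3}$ times the indicator function of $(-r/2,r/2)^3$. For a closed oriented polygonal chain $\Gamma$ with unit tangent $\Vt$, we set
\[
J_\Gamma(\VE):=\int_\Gamma(b_r*\VE)\cdot\Vt\,ds .
\]
This is additive in $\Gamma$ and vanishes on gradients.

\subsection{The energy of a wire}

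A \emph{loop} is a simple closed oriented polygon $\Gamma$ along the edges of the lattice $4r\Z^3$. Consider the closed axis-parallel cubes of side $r$ centered at the points of $\Gamma\cap r\Z^3$. Their number is $n=\ell/r$, where $\ell$ is the length of $\Gamma$. The interior $D$ of their union is a Lipschitz domain, which we call the \emph{wire}. A cube is a \emph{corner} if $\Gamma$ turns at its center, and it is \emph{straight} otherwise. At least three straight cubes lie between any two corners. Hence the number $n'$ of straight cubes is at least $3n/4$.

\begin{lemma}\label{lem:wire}
Every $\VE\in\VH(\curl,D)$ satisfies $\|\VE\|_D\ge(r/n)^{1/2}|J_\Gamma(\VE)|$. Moreover, there is $\varphi\in H^1(D)$ with
\[
\|\VE-\nabla\varphi\|_D\le(r/n')^{1/2}|J_\Gamma(\VE)|+Cr\|\curl\VE\|_D ,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We have $J_\Gamma(\VE)=(\VE,\Vj)_D$ with $\Vj:=b_r*(\Vt\,ds)$. This field is divergence-free in $\R^3$ and supported in $\overline D$. It is the Raviart--Thomas field with unit flux along the wire. In a straight cube it equals $r^{-2}\Vt$. In a corner it has two components, each varying linearly between $0$ and $r^{-2}$ in modulus. The integral of $|\Vj|^2$ over a cube is $1/r$ or $2/(3r)$, respectively. Thus $\|\Vj\|_D^2\le n/r$, which proves the first claim.

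Let $S_l$, $l\in\Z/n'\Z$, be the straight cubes in their order along $\Gamma$. Let $G_l$ be the interior of the union of $S_l$, $S_{l+1}$ and the corner between them, if there is one. Up to scaling and rigid motions, $G_l$ is one of two fixed domains. By (F1),
\[
\VE=\nabla\varphi_l+\Vw_l\quad\text{in }G_l,\qquad\|\Vw_l\|_{G_l}\lesssim r\|\curl\VE\|_{G_l}.
\]
Let $d_l$ be the mean value of $\varphi_l-\varphi_{l-1}$ over $S_l$. Its gradient there is $\Vw_{l-1}-\Vw_l$, so Poincar\'e's inequality gives
\[
\|\varphi_l-\varphi_{l-1}-d_l\|_{S_l}\lesssim r^2\|\curl\VE\|_{G_{l-1}\cup G_l}.
\]
Adding constants to the $\varphi_l$ leaves $d:=\sum_ld_l$ unchanged, and it allows us to arrange $d_l=d/n'$ for all $l$.

Let $\chi_l$ be the affine function on $S_l$ that is $0$ on the face where $\Gamma$ enters and $1$ on the face where it leaves. Put $\varphi:=(1-\chi_l)\varphi_{l-1}+\chi_l\varphi_l$ in $S_l$, and $\varphi:=\varphi_l$ in the corner contained in $G_l$. The traces agree on common faces, so $\varphi\in H^1(D)$. The product rule and the two estimates above give
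\[
\VE-\nabla\varphi=\Vw-d\,\Vh,\qquad \Vh:=\frac1{n'}\sum_l1_{S_l}\nabla\chi_l,\qquad\|\Vw\|_D\lesssim r\|\curl\VE\|_D .
\]
We have $\|\Vh\|_D^2=r/n'$, $(\Vh,\Vj)_D=1$ and $(\nabla\varphi,\Vj)_D=0$. Hence $d=(\Vw,\Vj)_D-J_\Gamma(\VE)$, and
\[
\|\VE-\nabla\varphi\|_D\le\|\Vh\|_D\,|J_\Gamma(\VE)|+\bigl(1+\|\Vh\|_D\|\Vj\|_D\bigr)\|\Vw\|_D .
\]
Since $\|\Vh\|_D\|\Vj\|_D\le(n/n')^{1/2}\le2$, the second claim follows.
\end{proof}

\subsection{The flux through a coil}

Let $K=[0,s]^3$ with $s\in4r\Z$, and let $\nu\ge1$ be an integer with $s/\nu\ge32r$. Choose heights $y_l\in4r\Z$ with $|y_l-(l-\frac12)s/\nu|\le4r$ for $l=1,\dots,\nu$. Let $R_l$ be the boundary of the square $[0,s]^2\times\{y_l\}$, oriented counterclockwise about $\Ve_3$.

The \emph{coil} with $\nu$ turns on $K$ is the following lattice path from $(0,0,0)$ to $(0,0,s)$. It climbs the edge $x_1=x_2=0$. On reaching the height $y_l$, it follows $R_l$ up to the point $(0,4r,y_l)$. It then passes through $(0,4r,y_l+4r)$ to $(0,0,y_l+4r)$ and continues to climb.

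The coil is a simple path. It lies in the \emph{mantle} of $K$, by which we mean the union of the four closed faces parallel to the axis $\Ve_3$. Its length is $4s\nu+s$, and it has $O(\nu)$ corners. As a chain, it is the sum of $R_1,\dots,R_\nu$, the edge, and $\nu$ square loops of side $4r$.

\begin{lemma}\label{lem:coil}
Let $U$ be an open set that contains all points within distance $r$ of $K$. Let $\VE\in\VH(\curl,U)$ and $\VB=\curl\VE$. Then
\[
\Bigl|\sum_{l=1}^\nu J_{R_l}(\VE)-\frac\nu s\int_KB_3\,dx\Bigr|\le C_s\,r^{-1/2}\|\VB\|_U ,
\]
where $C_s$ depends only on $s$.
\end{lemma}

\begin{proof}
Let $\chi(x_1,x_2)$ be the average of the indicator function of $[0,s]^2$ over the square of side $r$ centered at $(x_1,x_2)$. Put $\sigma(x_3):=r^{-1}\sum_l1_{\{|x_3-y_l|<r/2\}}$. Stokes' theorem gives $\sum_lJ_{R_l}(\VE)=\int\chi\sigma B_3$.

The function $F(x_3):=\int_{-\infty}^{x_3}(\sigma-\frac\nu s1_{[0,s]})$ is supported in $[0,s]$. It satisfies $|F|\le2$ by the choice of the heights. Testing $\Div\VB=0$ with $\chi F$ yields $\int\chi F'B_3=-\int F\,\VB\cdot\nabla\chi$. Consequently,
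\[
\sum_lJ_{R_l}(\VE)-\frac\nu s\int_KB_3=-\int F\,\VB\cdot\nabla\chi+\frac\nu s\int(\chi1_{[0,s]}(x_3)-1_K)B_3 .
\]
Both integrands on the right are supported in a set of volume $O(r)$. Since $|\nabla\chi|\lesssim1/r$ and $\nu/s\le1/r$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Assembly of the wires}

\begin{proof}[Proof of Proposition~\ref{prop:synthesis}]
Let $\mathcal O:=\Omega$ in (B) and $\mathcal O:=\R^3$ in (P). In (P) we call sets \emph{disjoint} only if they and all their $\Z^3$-translates are pairwise disjoint. All constants below are independent of $k$.

\emph{Step 1: the cubes.} A small $L^2$-perturbation of the $\Vm_i$ with support in a fixed bounded set changes $q(\VB)$ by a small multiple of $\|\VB\|^2$. We first approximate the $\Vm_i$ by finitely supported piecewise constant fields on one fine dyadic grid, and we split each value into its three Cartesian components. Then we shrink the cube of each resulting term concentrically, by a small dyadic amount that is different for each term. Omitting zero terms, we may therefore assume that
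\[
\Vm_i=\sum_{p\in\mathcal P_i}\gamma_p1_{K_p}\Vv_p,\qquad\gamma_p>0,\qquad\Vv_p\in\{\pm\Ve_1,\pm\Ve_2,\pm\Ve_3\}.
\]
Here the $\mathcal P_i$ are disjoint finite index sets, and $K_p\subset\mathcal O$ is a closed cube of side $s_p$ with dyadic vertices. The surfaces $\partial K_p$ are disjoint, although the cubes themselves may be nested. The mantle of $K_p$ is taken with respect to the axis $\Vv_p$.

\emph{Step 2: the links.} On each $K_p$ choose an edge that runs from a vertex $x_p^-$ to the vertex $x_p^+=x_p^-+s_p\Vv_p$. Order each $\mathcal P_i$ cyclically. The mantles are disjoint and open at both ends, so removing them and, in (P), their translates does not disconnect $\mathcal O$. We can thus join each $x_p^+$ to the point $x_{p'}^-$ of the successor $p'$ by a polygonal arc in $\mathcal O$ that meets the mantles only at its endpoints. We let each arc begin and end with a short prolongation of the chosen edges.

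By general position in three dimensions, the arcs can be taken simple and disjoint. We replace their middle parts by nearby paths in a sufficiently fine dyadic lattice and erase any cycles. This preserves all these properties. We call the resulting arcs \emph{links}.

The cubes and links are now fixed, and all constants may depend on them. Let $U:=\Omega$ in (B). In (P), let $U$ be an open ball that contains the cubes and links, so that $\|\VB\|_U\lesssim\|\VB\|$ for quasi-periodic $\VB$.

\emph{Step 3: the loops.} Let $r$ be a small power of $1/2$, and define
\[
c_i:=4\sum_{p\in\mathcal P_i}\gamma_ps_p^2,\qquad
N:=\Bigl(32r\max_{i,\,p\in\mathcal P_i}c_i\gamma_p\Bigr)^{-1},\qquad
\nu_p:=\lfloor Nc_i\gamma_ps_p\rfloor\quad(p\in\mathcal P_i).
\]
Then $N$ is a fixed multiple of $1/r$, and $s_p/\nu_p\ge32r$. After a rotation and translation of the model coil, we place on $K_p$ a coil with $\nu_p$ turns and axis $\Vv_p$ that runs from $x_p^-$ to $x_p^+$. The coils and links with index $i$ form a loop $\Gamma_i$, and these loops are disjoint.

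The loop $\Gamma_i$ has length $\ell_i=Nc_i^2+O(1)$ and $O(N)$ corners. Its wire $D_i$ consists of $n_i=\ell_i/r$ cubes, of which $n_i'=n_i(1+O(1/N))$ are straight. With $\beta:=1/(Nr^2)$ we obtain
\begin{equation}\label{eq:weights}
\frac{\beta r}{n_i}=\frac{1+O(1/N)}{(Nc_i)^2},\qquad
\frac{\beta r}{n_i'}=\frac{1+O(1/N)}{(Nc_i)^2},\qquad \beta r^2=\frac1N .
\end{equation}

\emph{Step 4: the circulations.} Let $\VE\in V$ and $\VB:=\curl\VE$. Subtract from $\Gamma_i$ the large squares $R_l$ of all its coils. The remainder is a closed chain $\Gamma_i'$ that consists of the links, the chosen edges and $O(N)$ squares of side $4r$. Its total length is bounded.

Write $\VE=\Vw+\nabla\psi$ on $U$ according to (F1). H\"older's and Sobolev's inequalities give
\[
|J_{\Gamma_i'}(\VE)|=|J_{\Gamma_i'}(\Vw)|\lesssim r^{-1/2}\|\Vw\|_{L^6(U)}\lesssim N^{1/2}\|\VB\| .
\]
We apply Lemma~\ref{lem:coil} to each coil and use $|\nu_p/s_p-Nc_i\gamma_p|\le1/s_p$. This yields
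\begin{equation}\label{eq:circulation}
\Bigl|\frac{J_{\Gamma_i}(\VE)}{Nc_i}-\int\VB\cdot\Vm_i\,dx\Bigr|\lesssim N^{-1/2}\|\VB\| .
\end{equation}

\emph{Step 5: the coefficient.} Set $a:=\beta$ in the wires $D_i$ and, in (P), in their translates. Elsewhere set $a:=\alpha$, where $\alpha>0$ is still to be chosen. The wires are disjoint. In (P), quasi-periodicity shows that the integral of $|\VE|^2$ over the part of $Y$ covered by the translates of $D_i$ equals $\|\VE\|_{D_i}^2$. Hence Lemma~\ref{lem:wire}, \eqref{eq:weights} and \eqref{eq:circulation} give, in both settings,
\[
(a\VE,\VE)\ge\sum_i\beta\|\VE\|_{D_i}^2\ge\sum_i\frac{\beta r}{n_i}|J_{\Gamma_i}(\VE)|^2\ge q(\VB)-CN^{-1/2}\|\VB\|^2 .
\]
In the same way, the potentials $\varphi_i\in H^1(D_i)$ from Lemma~\ref{lem:wire} satisfy
\[
\sum_i\beta\|\VE-\nabla\varphi_i\|_{D_i}^2\le q(\VB)+CN^{-1/2}\|\VB\|^2 .
\]
We fix $r$ so small that $CN^{-1/2}\le\eta/2$. This proves \eqref{eq:lower}.

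It remains to extend the potentials. Normalize $\varphi_i$ to have mean value zero on $D_i$. Then $\|\varphi_i\|_{H^1(D_i)}\le C_r(\|\VE\|+\|\VB\|)$ by Lemma~\ref{lem:wire} and Poincar\'e's inequality. Disjoint loops have distance at least $4r$, so the $r$-neighborhoods of the wires are disjoint. For small $r$ they lie in $\mathcal O$. Since $D_i$ is a Lipschitz domain, $\varphi_i$ has an $H^1$-extension supported in this neigh\-bor\-hood, with a bound of the same form.

Let $\varphi:=\sum_i\varphi_i$ in (B), and $\varphi:=\sum_i\sum_{g\in\Z^3}e^{ik\cdot g}\varphi_i(\cdot-g)$ in (P). Then $\varphi\in V^0$ and
\[
\bigl(a(\VE-\nabla\varphi),\VE-\nabla\varphi\bigr)\le q(\VB)+\frac\eta2\|\VB\|^2+\alpha\,C_r'\bigl(\|\VE\|^2+\|\VB\|^2\bigr).
\]
The constant $C_r'$ does not depend on $\alpha$, $k$ or $\VE$. The choice $\alpha\le\eta/(2C_r')$ gives \eqref{eq:upper}.
\end{proof}

\section*{Conclusion}

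We determined the homogenization limits of $\VH(\curl)$-problems when neither the geometry nor the contrast is restricted. Symmetry and nonnegativity are the only properties of the solution operator that survive. For nonmagnetic two-phase media, every compact nonnegative operator is a norm limit of inverse Maxwell operators, and every continuous band structure that respects the two elementary constraints can be approximated uniformly. Quasi-locality of the homogenized problem is thus a consequence of bounded contrast or of further assumptions on the geometry.

The constructions need intricate wires and large contrast, and we have not tried to optimize either. We have also not determined the closure for a fixed domain and a fixed unit of frequency under the simultaneous constraints $\mu=1$ and $\eps\ge1$. In that case the finite speed of light imposes further restrictions.

\end{document}
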